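# Soare's low₂ conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lattice of computably enumerable supersets of any coinfinite low₂ c.e. set is isomorphic to the lattice of all c.e. sets. With a theorem of Shoenfield, this characterizes the low₂ c.e. degrees. The isomorphism is $\Delta^0_3$, which is optimal. More generally, the c.e. sets induce the same lattice on every infinite low₂ set below $\emptyset'$. The proof uses the values of finite games on $e$-states and requires no extension theorem.

## 1. Introduction

Let $\mathcal E$ be the lattice of c.e. sets, and let $\mathcal L(A)$ be the lattice of c.e. supersets of a c.e. set $A$. A star denotes the quotient modulo finite sets. A set $A$ is *low₂* if $A''\le_T\emptyset''$.

Soare conjectured that $\mathcal L^*(A)\cong\mathcal E^*$ for every coinfinite low₂ c.e. set $A$; see [2, 3]. Cholak and Epstein pose the question again in [4]. A positive answer, attributed to Harrington, Lachlan, Maass and Soare, was announced in [6]. However, Cholak, Downey and Greenberg [3] report that no proof has appeared and that the problem remains open.

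### Previous results

For a coinfinite c.e. set $A$, the isomorphism $\mathcal L^*(A)\cong\mathcal E^*$ was known in the following cases.

* Soare [14] proved it when $\overline A$ is semilow, in particular when $A$ is low.
* Maass [10] proved that an *effective* isomorphism exists exactly when $\overline A$ is semilow$_{1.5}$, that is, when $\{e: W_e\setminus A\text{ is infinite}\}$ is $\Pi^0_2$.
* Cholak [1] proved it when $\overline A$ is semilow₂ and $A$ has the outer splitting property.

Each of these hypotheses implies the outer splitting property. Downey, Jockusch and Schupp [5] showed that every nonlow c.e. degree contains a c.e. set without that property.

Much less was known for arbitrary coinfinite low₂ c.e. sets $A$. Lachlan [8] proved that $A$ has a maximal superset. The strongest result is that of Cholak, Downey and Greenberg [3]: for each $\Sigma^0_3$ Boolean algebra, there is a c.e. set $H\supseteq A$ with $\mathcal L^*(H)$ isomorphic to that algebra.

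### New results

**Theorem A.** *If $A$ is a coinfinite low₂ c.e. set, then $\mathcal L(A)\cong\mathcal E$ and $\mathcal L^*(A)\cong\mathcal E^*$.*

We prove a more general statement. For $X\subseteq\omega$, put
$$\mathcal E(X)=\{W_e\cap X:e\in\omega\},\qquad T(X)=\{e:\forall k\ \exists x\in X\ \ \langle k,x\rangle\in W_e\}.$$
The set $T(X)$ is $\Pi^0_2(X)$, so it is $\Sigma^0_3$ whenever $X$ is low₂.

**Theorem B.** *Let $X_0,X_1$ be infinite $\Delta^0_2$ sets such that $T(X_0)$ and $T(X_1)$ are $\Sigma^0_3$. Then there is a bijection $\pi:X_0\to X_1$ such that $S\mapsto\pi[S]$ is an isomorphism from $\mathcal E(X_0)$ onto $\mathcal E(X_1)$. Moreover, $\emptyset''$ computes $\pi$ and computes indices, modulo finite sets, for images and preimages.*

Theorem A is the case $X_0=\overline A$, $X_1=\omega$, because $W\mapsto W\setminus A$ identifies $\mathcal L(A)$ with $\mathcal E(\overline A)$.

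Shoenfield [12] showed that every nonlow₂ c.e. degree contains a coinfinite c.e. set with no maximal superset. Since $\mathcal E^*$ has coatoms, we obtain a characterization.

**Corollary C.** *A c.e. degree is low₂ if and only if $\mathcal L^*(A)\cong\mathcal E^*$ for every coinfinite c.e. set $A$ of that degree.*

Taking preimages under the isomorphism extends the superset theorems of [3, 8] to all lattices of supersets.

**Corollary D.** *If $A$ is a coinfinite low₂ c.e. set and $B$ is any c.e. set, then some c.e. set $H\supseteq A$ has $\mathcal L^*(H)\cong\mathcal L^*(B)$.*

The oracle $\emptyset''$ for the index maps cannot be lowered to $\emptyset'$. If an isomorphism $\mathcal L^*(A)\to\mathcal E^*$ has a $\Delta^0_2$ index map, then $\{e:W_e\setminus A\text{ is infinite}\}$ is $\Pi^0_2$. By [5], this fails for some low₂ c.e. sets. Also, the $\Delta^0_2$ hypothesis in Theorem B cannot be dropped, since there are low₂ cohesive sets [7].

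### The method

As usual, we build a partner for each c.e. set on each of two copies of $\omega$. We must ensure that the same Boolean combinations, or *states*, are infinite in $X_0$ and in $X_1$.

We use a tree on which numbers move, as in the $\Delta^0_3$ automorphism method [1, 6]. From [3] we take the idea of certifying membership in $X_i$ by a $\emptyset'$-computable dominating function. The obstacle identified in [3] is that certification takes time, during which a number may leave the state in which it is needed.

To overcome this, we encode the known finite states as the payoff of a finite game, and we play that game optimally on both copies of $\omega$. (The view of c.e. constructions as games goes back to Lachlan [9].) The game singles out certain states, called *stations*, with two properties.

1. The opponent can move only finitely many members of $X_i$ out of a station (Lemma 8). Numbers can therefore wait there for certification.
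2. A supply of members of $X_i$ in the stations is enough to keep us out of lost positions in the following games (Lemmas 3 and 10).

The proof of Theorem B is self-contained. "Almost all" means "all but finitely many".

## 2. Domination

The following is a version of Martin's domination argument [11].

**Lemma 1.** *Suppose $X$ is $\Delta^0_2$ and $T(X)$ is $\Sigma^0_3$. There is a function $g\le_T\emptyset'$ with the following property. If $(S_k)_{k\in\omega}$ is uniformly c.e. and every $S_k$ meets $X$, then $\min(S_k\cap X)<g(k)$ for almost all $k$.*

*Proof.* Write $e\in T(X)\iff\exists w\,\forall u\,R(e,w,u)$, with $R\le_T\emptyset'$. Given $e,w,k$, use $\emptyset'$ to search simultaneously for a $u$ with $\neg R(e,w,u)$ and for an $x\in X$ with $\langle k,x\rangle\in W_e$. At least one exists, so the search halts. Let $g(k)$ exceed every $x$ found in the searches with $e,w\le k$.

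Let $e$ be an index of $\{\langle k,x\rangle:x\in S_k\}$, and let $w$ witness $e\in T(X)$. For each $k\ge e,w$, the search finds a member of $S_k\cap X$, and this member is below $g(k)$. ∎

## 3. Finite games

Let $C\subseteq\omega$ be finite. A *state* is a subset of $C$. For $i\in\{0,1\}$, an *$i$-move* from a state $\nu$ is a state $\xi\supseteq\nu$ such that every element of $\xi\setminus\nu$ has parity $i$. The move is *proper* if $\xi\ne\nu$.

A *payoff on $C$* is a function $p$ from states to $\mathbb Q$. Player 0 wants a large payoff and Player 1 a small one. For a function $f$ on states, write $f^i=(-1)^if$. Thus $p^i$ is the payoff to Player $i$.

**Lemma 2.** *For every payoff $p$ there is a unique function $v=v_p$, its* value, *such that for all $i$ and $\nu$:*

* **(V1)** *$v^i(\xi)\le v^i(\nu)$ for every $i$-move $\xi$ from $\nu$;*
* **(V2)** *if $p^i(\nu)<v^i(\nu)$, then some proper $i$-move $\xi$ from $\nu$ has $v(\xi)=v(\nu)$.*

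*The value is computable from $p$ and has the following properties.*

(a) *If $p\le q$ pointwise, then $v_p\le v_q$.*

(b) *Let $q$ be a payoff on $C'\supseteq C$, and let $h$ be nondecreasing. If $p(\nu\cap C)=h(q(\nu))$ for all $\nu\subseteq C'$, then $v_p(\nu\cap C)=h(v_q(\nu))$ for all $\nu\subseteq C'$.*

*Proof.* We define $v(\nu)$ by downward induction on $\nu$. Let $a$ be the maximum of $v$ over the proper 0-moves from $\nu$, and let $b$ be its minimum over the proper 1-moves. Here $\max\emptyset=-\infty$ and $\min\emptyset=+\infty$.

If $\xi$ is a proper 0-move and $\eta$ is a proper 1-move, then (V1) at $\xi$ and at $\eta$ gives
$$v(\xi)\le v(\xi\cup\eta)\le v(\eta).$$
Hence $a\le b$.

At $\nu$, condition (V1) says that $a\le v(\nu)\le b$. Given this, (V2) says that $v(\nu)=a$ if $p(\nu)<v(\nu)$, and that $v(\nu)=b$ if $p(\nu)>v(\nu)$. The unique solution is
$$v(\nu)=\max\{a,\min\{p(\nu),b\}\}.$$
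This formula also proves (a) by induction.

For (b), both $h\circ v_q$ and $\nu\mapsto v_p(\nu\cap C)$ satisfy (V1) and (V2) for the payoff $h\circ q$. By uniqueness they are equal. ∎

Say that $q$ *refines* $p$ if the hypothesis of (b) holds for some nondecreasing $h$ with $h(z)\in\{0,z\}$ for all $z$. Say that $q$ is an *$i$-refinement* of $p$ if, in addition, $q^i(\nu)\le p^i(\nu\cap C)$ for all $\nu$. Both relations are transitive. By Lemma 2, an $i$-refinement satisfies
$$v_q^i(\nu)\le v_p^i(\nu\cap C).\tag{1}$$

**Definition.** A state $\mu$ is an *$i$-station* of $p$ if $p(\mu)=v_p(\mu)=0$ and $v_p^i(\xi)<0$ for every proper $i$-move $\xi$ from $\mu$.

For $n\in\mathbb Z$, let $C_n=\{c\in\omega:c\le n\}$. Thus $C_n=\emptyset$ for $n<0$.

**Lemma 3.** *Let $n\ge0$, $i=n\bmod2$ and $j=1-i$. Let $p,q,r$ be payoffs on $C_{n-2},C_{n-1},C_n$ respectively. Suppose that $q$ is a $j$-refinement of $p$, that $r$ refines $q$, and that $v_r^i(\mu)\ge0$ for every $i$-station $\mu$ of $p$. Then, for all $\nu\subseteq C_{n-1}$,*
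$$v_q^i(\nu)\ge0\ \Longrightarrow\ v_r^i(\nu)\ge0.$$

*Proof.* Suppose not, and take an inclusion-maximal $\nu\subseteq C_{n-1}$ with $v_q^i(\nu)\ge0>v_r^i(\nu)$. By Lemma 2(b), $v_q(\nu)\in\{0,v_r(\nu)\}$, so $v_q(\nu)=0$. By (V1) for $r$ and maximality,
$$v_q^i(\xi)<0\quad\text{for every proper $i$-move $\xi\subseteq C_{n-1}$ from $\nu$.}\tag{2}$$
Thus (V2) for $q$ gives $q^i(\nu)\ge0$.

Suppose $q^i(\nu)>0$. Then $r(\nu)=q(\nu)$, so $r^j(\nu)<0<v_r^j(\nu)$. By (V2), some proper $j$-move $\xi$ from $\nu$ has $v_r(\xi)=v_r(\nu)$. Since $n$ has parity $i$, we have $\xi\subseteq C_{n-1}$. Lemma 2(b) gives $v_q(\xi)=v_q(\nu)=0$, contradicting maximality. Therefore $q(\nu)=0$.

Put $\mu=\nu\cap C_{n-2}$. Since $q$ refines $p$, we have $p(\mu)=v_p(\mu)=0$. If $\eta\subseteq C_{n-2}$ is a proper $i$-move from $\mu$, then $\nu\cup\eta$ is a proper $i$-move from $\nu$. By (1), applied with $j$, and by (2),
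$$v_p^i(\eta)\le v_q^i(\nu\cup\eta)<0.$$
So $\mu$ is an $i$-station of $p$. But $\nu$ is a $j$-move from $\mu$, so (V1) gives $v_r^i(\mu)\le v_r^i(\nu)<0$. This contradicts the hypothesis. ∎

## 4. The construction

Fix $X_0,X_1$ as in Theorem B. Fix one function $g$ satisfying Lemma 1 for both sets, by taking a maximum. Let $X_{d,s}$ and $g_s$ be computable approximations converging pointwise to $X_d$ and $g$.

### 4.1 The tree

Each node $\gamma$ is either a *test* or a *gate*. It has a *rank* $n(\gamma)\ge-3$ and a payoff $p_\gamma$ on $C_{n(\gamma)}$, with value $v_\gamma$. Its *side* is $n(\gamma)\bmod2$, and its length is $|\gamma|$.

* The root is a gate of rank $-3$ with payoff $0$.
* A gate $\alpha$ of rank $n-1$ has one child. This is a test of rank $n$ with payoff $\nu\mapsto p_\alpha(\nu\cap C_{n-1})$.
* Let $\gamma$ be a test of rank $n$ and side $i$. For each $m\ge\max(n,0)$, it has the following children of *index* $m$, all of rank $n$:
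  * for each $\nu\subseteq C_n$ with $p_\gamma(\nu)=0$, a test $\gamma^\frown(\nu,m)$, whose payoff $p$ agrees with $p_\gamma$ except that $p^i(\nu)=-1/(|\gamma|+1)$;
  * a gate $\gamma^\frown m$, with payoff $p_\gamma$.

Order the children of a test from left to right by index. Within one index, put the tests first, in a fixed order, and the gate last. Every node then has only finitely many siblings to its left.

Write $\beta\sqsubseteq\gamma$ if $\beta$ is an initial segment of $\gamma$. For a test $\gamma$, each nonzero value of $p_\gamma$ has absolute value at least $1/|\gamma|$. So the function $h$ that sends $z$ to $0$ when $|z|<1/|\gamma|$, and otherwise fixes $z$, shows that the payoffs of the children of $\gamma$ refine $p_\gamma$. Consequently:

* if $\beta\sqsubseteq\gamma$, then $p_\gamma$ refines $p_\beta$;
* if $\beta\sqsubseteq\gamma$ are gates of ranks $n-1$ and $n$, then $p_\gamma$ is an $(n\bmod2)$-refinement of $p_\beta$.

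Write $\alpha<\beta$ if $\alpha$ lies to the left of $\beta$ or properly extends $\beta$. This is the Kleene–Brouwer order. The cone $[\beta]=\{\gamma:\beta\sqsubseteq\gamma\}$ is an interval in this order, with greatest element $\beta$. For each $x$, the nodes of length at most $x$ are well-ordered by $<$.

### 4.2 Balls and their states

Take two disjoint copies of $\omega$, called side 0 and side 1. Their elements are *balls*. A ball $x$ on side $d$ is *good* if $x\in X_d$. Each ball has a *position* $\operatorname{pos}(x)$ on the tree, initially the root. We say that $x$ is *in* $[\beta]$ if its position is.

Each gate $\alpha$ of rank $c\ge0$ enumerates a set $B_\alpha$ of balls on side $1-(c\bmod2)$.

A node $\gamma$ is *relevant to side $d$* if it is a gate, or a test of side $d$. For such a node and $c\in C_{n(\gamma)}$, put
$$Z^d_{\gamma,c}=\begin{cases}W_{\lfloor c/2\rfloor}&\text{if }c\equiv d\pmod2,\\ B_\alpha&\text{otherwise, where $\alpha\sqsubseteq\gamma$ is the gate of rank $c$.}\end{cases}$$
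Relevance ensures that this gate exists.

The *$\gamma$-state* of a side-$d$ ball $x$ at a given moment is the set of $c\in C_{n(\gamma)}$ such that $x$ has been enumerated into $Z^d_{\gamma,c}$. It only grows, and its limit is the *final $\gamma$-state*. If $\beta\sqsubseteq\gamma$ are both relevant to side $d$, the $\beta$-state is the $\gamma$-state intersected with $C_{n(\beta)}$.

Thus on side $d$, the given enumerations make $d$-moves and we make $(1-d)$-moves.

A test $\gamma^\frown(\nu,m)$ of side $i$ represents the following *assertion*: no good ball $x\ge m$ on side $i$ has final $\gamma$-state $\nu$.

### 4.3 Tickets

Let $\alpha$ be a gate of side $i$ with parent $\gamma$. It requests good balls by means of *tickets*. A ticket is a number $k$ equipped with:

* an $i$-station $\mu_k$ of $p_\gamma$;
* a *target* node extending or equal to $\alpha$;
* a finite set $D_k$ of side-$i$ balls, initially empty.

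When $k$ *picks* a ball, the ball enters $D_k$ and is *held* by $k$. A held ball may later be *discarded*, which removes it from $D_k$, or *delivered*, which leaves it in $D_k$. In either case $k$ stops holding it. Tickets of different gates may hold the same ball.

To *initialize* a gate is to cancel all its tickets. A cancelled ticket holds no balls and never acts again.

Tickets are issued in batches. To *issue batch $t$* to $\alpha$ at a stage $s>t$, create one ticket for each $i$-station of $p_\gamma$. Each ticket is a number larger than $s$ and than all earlier tickets. Its target is $\delta_t$ if $\alpha\sqsubseteq\delta_t$, and is $\alpha$ otherwise. Here $\delta_t$ is the node defined at stage $t$ below, and $\delta_0$ is the root.

### 4.4 Stage $s\ge1$

**Step 1 (update).** Advance the enumeration of the sets $W_e$ to stage $s$. If a ticket $k$ of a gate with parent $\gamma$ holds a ball whose $\gamma$-state is no longer $\mu_k$, then $k$ discards that ball.

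**Step 2 (define $\delta_s$).** Start at the root, and stop on reaching a node of length $s$. From a gate, pass to its child. At a test $\gamma$ of side $i$, consider all its children of index at most $s$.

For each gate $\alpha$ among these children, do the following.

1. Let $t$ be the number of visits to $\alpha$ since its last initialization, or since the start if there has been none. Issue batch $t$ to $\alpha$, unless it has already been issued during that period.
2. Go through the current tickets $k$ of $\alpha$ in order. If $D_k\cap X_{i,s}=\emptyset$, then $k$ picks the least side-$i$ ball $x$, if there is one, such that
   * $k<x\le s$ and $\alpha<\operatorname{pos}(x)\le\gamma$;
   * the $\gamma$-state of $x$ is $\mu_k$;
   * no ticket of $\alpha$ currently holds $x$.

The gate $\alpha$ is now *ready* if, for each of its current tickets $k$, some $x\in D_k\cap X_{i,s}$ satisfies $x<g_s(k)$.

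A test child $\gamma^\frown(\nu,m)$ that has been visited $N$ times in all is *ready* if no side-$i$ ball $x\in X_{i,s}$ with $m\le x\le m+N$ currently has $\gamma$-state $\nu$.

Pass to the leftmost ready child of index at most $s$. If there is none, stop.

Let $\delta_s$ be the node at which we stop. The nodes $\beta\sqsubseteq\delta_s$ are *visited* at stage $s$.

**Step 3 (initialize).** Initialize all gates to the right of $\delta_s$.

**Step 4 (deliver).** Each ticket of each gate $\alpha\sqsubseteq\delta_s$ delivers all the balls it holds. These balls move to that ticket's target.

**Step 5 (pull).** On both sides, move each ball $x\le s$ with $\delta_s{\restriction}x<\operatorname{pos}(x)$ to $\delta_s{\restriction}x$. Here $\delta_s{\restriction}x=\delta_s$ if $|\delta_s|\le x$.

**Step 6 (play).** For each side $d$, consider each side-$d$ ball $x\le s$ that no ticket holds. Let $\gamma$ be the longest initial segment of $\operatorname{pos}(x)$ relevant to side $d$, and let $\nu$ be the $\gamma$-state of $x$.

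If $p_\gamma^d(\nu)>v_\gamma^d(\nu)$, then (V2) for Player $1-d$ provides a proper $(1-d)$-move $\xi$ from $\nu$ with $v_\gamma(\xi)=v_\gamma(\nu)$. Take the first such $\xi$, and enumerate $x$ into $Z^d_{\gamma,c}$ for every $c\in\xi\setminus\nu$.

This completes the construction. It is computable, so the sets $B_\alpha$ are uniformly c.e.

## 5. Verification

### 5.1 Movement of balls

**Lemma 4.**

(a) *While a ticket of a gate $\alpha$ with parent $\gamma$ holds $x$, we have $\alpha<\operatorname{pos}(x)\le\gamma$. In particular, $x$ is in $[\gamma]$ but not in $[\alpha]$.*

(b) *Step 4 is unambiguous. Positions only decrease, and every ball has a final position. Distinct tickets of one gate deliver distinct balls.*

(c) *A ticket picks a given ball at most once. Every ball is either eventually never held, or eventually held forever by some one ticket.*

*Proof.* Statement (a) holds when $x$ is picked. Assume it holds just before Step 4 of stage $s$.

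Let $\alpha\sqsubset\alpha'\sqsubseteq\delta_s$ be gates. The balls held by tickets of $\alpha$ are outside $[\alpha]$, and those held by tickets of $\alpha'$ are inside $[\alpha]$. Also, two tickets of one gate never hold the same ball simultaneously. So Step 4 is unambiguous. Deliveries lower positions by (a), and pulls do so by definition.

Suppose a ticket of $\alpha$ still holds $x$ after Step 4. Then $\alpha$ is neither an initial segment of $\delta_s$ nor to its right. Hence $\alpha<\delta_s\le\delta_s{\restriction}x$, and Step 5 preserves (a).

Suppose also that another gate $\alpha'\sqsubseteq\delta_s$ delivered $x$ in Step 4. Then $\alpha<\alpha'$. The node $\alpha$ cannot properly extend $\alpha'$, because $x$ would then have been in $[\alpha']$ before delivery. So $\alpha$ is to the left of $\alpha'$, and hence of the new position of $x$. This proves (a).

The target of ticket $k$ has length less than $k$, and $k$ picks only balls greater than $k$. Thus $|\operatorname{pos}(x)|\le x$ always, and $x$ moves only finitely often. After a ticket of $\alpha$ delivers $x$, we have $\operatorname{pos}(x)\le\alpha$ forever, so no ticket of $\alpha$ picks $x$ again. This proves (b).

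A ball discarded by $k$ never returns to state $\mu_k$. Together with the previous paragraph, this shows that $k$ picks each ball at most once. Only tickets $k<x$ can pick $x$, so (c) follows. ∎

Call the root *true*. A child of a true node is *true* if it is the leftmost child visited infinitely often. We do not yet know that every true node has a true child.

If $\beta$ is true, then $\delta_s$ is to the left of $\beta$ for only finitely many $s$. In particular, a true gate is initialized only finitely often. Call a ticket *permanent* if it is never cancelled.

**Lemma 5.** *Let $\alpha$ be a true gate other than the root. For every $t$, it receives a permanent batch $t$. Each of its permanent tickets delivers a good ball and picks only finitely many balls.*

*Proof.* The first assertion holds because $\alpha$ is visited infinitely often and initialized finitely often.

Let $i$ be the side of $\alpha$, and let $k$ be a permanent ticket. At each visit $s$ to $\alpha$ after $k$ is issued, some $x\in D_k\cap X_{i,s}$ satisfies $x<g_s(k)$. This ball has been delivered by the end of the stage.

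The sequence $(g_s(k))_s$ is bounded, so the same $x$ occurs infinitely often. Hence $x\in X_i$. Since $x$ stays in $D_k$, the ticket eventually stops picking. ∎

**Lemma 6.** *Let $\beta$ be true.*

(a) *Almost all balls have their final position in $[\beta]$.*

(b) *If $\beta$ has no true child and $\alpha$ is a child of $\beta$, then only finitely many balls ever have a position $\le\alpha$.*

*Proof.* For (a), let $L$ be the set of nodes to the left of $\beta$. For (b), let $L=\{\tau:\tau\le\alpha\}$. In both cases, $L$ is closed under extension and contains $\delta_s$ for only finitely many $s$. We show that only finitely many balls enter $L$.

Only finitely many balls move at the stages with $\delta_s\in L$. At any other stage, a ball can enter $L$ only by a delivery from a gate $\alpha'\notin L$ to a target in $L$. A node outside $L$ with an extension in $L$ is an initial segment of $\beta$, so $\alpha'$ is one of finitely many true gates. The ticket belongs to a batch $t$ with $\delta_t\in L$. There are only finitely many such tickets. Each delivers finitely many balls, either because it is cancelled or by Lemma 5.

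This proves (b). For (a), note also that every ball $x\ge|\beta|$ has position $\le\beta$ after a visit to $\beta$ at a stage $s\ge x$. ∎

### 5.2 Consequences of optimal play

**Lemma 7.**

(a) *If a test $\gamma^\frown(\nu,m)$ is visited infinitely often, then its assertion holds.*

(b) *If its assertion holds and it is visited finitely often, then it is ready at all sufficiently late visits to $\gamma$.*

(c) *Let $\beta$ be true and relevant to side $d$. If $p_\beta^d(\nu)<0$, then only finitely many good side-$d$ balls have final $\beta$-state $\nu$.*

*Proof.* For (a), a counterexample $x$ would prevent readiness once $N\ge x$ and both its state and its membership approximation had settled. For (b), $N$ is eventually constant, so readiness concerns a fixed finite set of balls.

For (c), the nonzero payoff was introduced at some test $\gamma^\frown(\xi,m)\sqsubseteq\beta$ with $\xi=\nu\cap C_{n(\gamma)}$. The sign of the payoff shows that this test has side $d$. Apply (a). ∎

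**Lemma 8.** *Let $\beta$ be true and relevant to side $d$.*

(a) *While a side-$d$ ball is in $[\beta]$, the value $v_\beta^d$ of its $\beta$-state never increases.*

(b) *For almost all good side-$d$ balls, the final $\beta$-state $\nu$ satisfies*
$$0\le p_\beta^d(\nu)\le v_\beta^d(\nu).$$

(c) *Only finitely many good side-$d$ balls ever have a $\beta$-state $\nu$ with $v_\beta^d(\nu)<0$ while they are in $[\beta]$.*

*Proof.* (a) Step 1 makes $d$-moves, which do not increase $v_\beta^d$ by (V1). Step 6 preserves $v_\gamma$ for some $\gamma\sqsupseteq\beta$, so it preserves $v_\beta$ by Lemma 2(b).

(b) The first inequality follows from Lemma 7(c). For the second, Lemma 6 allows us to consider only good balls $x$ whose final position is in $[\beta]$.

Suppose first that $x$ is eventually never held. Let $\gamma\sqsupseteq\beta$ be the longest initial segment of its final position relevant to side $d$. Its final $\gamma$-state $\xi$ satisfies $p_\gamma^d(\xi)\le v_\gamma^d(\xi)$, since otherwise Step 6 would change it. By Lemma 2(b), the inequality passes to $\beta$.

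Otherwise, $x$ is eventually held forever by a ticket of some gate $\alpha$ with parent $\gamma$. By Lemma 4(a), $\gamma$ and $\beta$ are comparable under $\sqsubseteq$.

If $\beta\sqsubseteq\gamma$, we use the fact that the final $\gamma$-state of $x$ is a station. Both $p_\gamma$ and $v_\gamma$ vanish there, so $p_\beta(\nu)=v_\beta(\nu)=0$.

It remains to show that the case $\gamma\sqsubset\beta$ accounts for only finitely many good balls. The gate $\alpha$ is not an initial segment of $\beta$, since it would then deliver $x$. It is not to the right of $\beta$, since it would then be initialized. So it is one of the finitely many left siblings of initial segments of $\beta$. Each such gate is visited finitely often, and therefore has finitely many permanent tickets. Finally, a ticket that holds a good ball forever eventually stops picking.

(c) By Lemma 6, almost all such balls stay in $[\beta]$. By (a), their final states have $v_\beta^d<0$. They are therefore among the finitely many exceptions to (b). ∎

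### 5.3 The true path is infinite

The next lemma is the only place where we use the domination property of $g$.

**Lemma 9.** *Every true node has a true child.*

*Proof.* This is clear for gates. Suppose that $\gamma$ is a true test of side $i$ with no true child. Then each child of $\gamma$ is visited finitely often. It follows that
$$\text{no child of $\gamma$ is ready at all sufficiently late visits to $\gamma$.}\tag{3}$$
Otherwise that child, or one of the finitely many siblings to its left, would be visited infinitely often. Each gate child of $\gamma$ is also initialized finitely often, so it receives only finitely many tickets in all.

**Claim 1.** *Every $i$-station $\mu$ of $p_\gamma$ is the final $\gamma$-state of infinitely many good side-$i$ balls.*

Since $p_\gamma(\mu)=0$, the child $\gamma^\frown(\mu,m)$ exists for all large $m$. If the claim failed, its assertion would hold for large $m$. This contradicts (3), by Lemma 7(b).

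**Claim 2.** *There is a number $b$ such that no ticket of any child of $\gamma$ ever discards a good ball $x>b$.*

While such a ticket holds $x$, the ball is in $[\gamma]$ and Step 6 does not act on it. So it can leave its station only by a proper $i$-move. By the definition of a station, this makes $v_\gamma^i$ negative. The claim follows from Lemma 8(c).

**Claim 3.** *Every permanent ticket $k$ of a gate child $\alpha$ of $\gamma$ picks a good ball.*

Each ticket of $\alpha$ picks only finitely many good balls. Indeed, once it picks a good ball above $b$, it never discards that ball, so it eventually stops picking.

By Claim 1 and Lemma 6, there is therefore a good side-$i$ ball $y>k$ such that:

* no ticket of $\alpha$ ever picks $y$;
* the final $\gamma$-state of $y$ is $\mu_k$;
* the final position $\tau$ of $y$ satisfies $\alpha<\tau\le\gamma$.

At all sufficiently late visits $s$ to $\gamma$, the ball $y$ is eligible to be picked by $k$. Whenever $D_k\cap X_{i,s}=\emptyset$ at such a visit, $k$ must therefore pick a ball below $y$. By Lemma 4(c), this happens only finitely often. So $D_k$ is eventually constant and meets $X_{i,s}$ at all sufficiently late visits to $\gamma$. Hence it meets $X_i$, which proves Claim 3.

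Now define a sequence $(S_k)$. If $k$ is a permanent ticket of a child of $\gamma$, let $S_k$ be the set of balls it ever picks. Otherwise let $S_k=\omega$.

This sequence is uniformly c.e. By stage $k$ we know whether $k$ is ever issued to a child of $\gamma$. If it is not, we enumerate all of $\omega$. If it is, we enumerate its picks, and we enumerate all of $\omega$ if it is ever cancelled.

By Claim 3, every $S_k$ meets $X_i$. Lemma 1 gives a $k_0$ such that $\min(S_k\cap X_i)<g(k)$ for all $k\ge k_0$.

Take a gate child $\alpha=\gamma^\frown m$ with $m\ge\max(k_0,b)$. All its tickets exceed $m$, and its finite list of current tickets is eventually constant. Each ticket $k$ on the final list picks a good ball $x<g(k)$. Since $x>k>b$, this ball stays in $D_k$ forever. Thus $\alpha$ is ready at all sufficiently late visits to $\gamma$, contradicting (3). ∎

Passing from a test to a test child reduces the number of states with payoff $0$. So the true path contains only finitely many tests of each rank. It therefore contains a gate $\alpha_n$ of each rank $n\ge-3$. Being visited infinitely often is a $\Pi^0_2$ property, so the sequence $(\alpha_n)$ is computable in $\emptyset''$.

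### 5.4 The two sides have the same infinite states

**Lemma 10.** *For all $n$ and $d$, whenever a side-$d$ ball is in $[\alpha_n]$, its $\alpha_n$-state $\nu$ satisfies $v_{\alpha_n}^d(\nu)\le0$.*

*Proof.* We use induction on $n$. If $n<0$, the only state is $\emptyset$. Both $X_0$ and $X_1$ are infinite, so Lemma 7(c) gives $p_{\alpha_n}(\emptyset)=0$. Hence $v_{\alpha_n}(\emptyset)=0$.

Let $n\ge0$, $i=n\bmod2$ and $j=1-i$. Let $p,q,r$ be the payoffs of $\alpha_{n-2},\alpha_{n-1},\alpha_n$. Then $q$ is a $j$-refinement of $p$, and $r$ is an $i$-refinement of $q$. For side $i$, the conclusion follows from (1) and the induction hypothesis.

For side $j$, we first verify the remaining hypothesis of Lemma 3. Let $\mu$ be an $i$-station of $p$. The gate $\alpha_{n-2}$ is not the root, has side $i$, and has the same payoff as its parent.

There are infinitely many $t$ with $\alpha_n\sqsubseteq\delta_t$. For each of them, the permanent batch $t$ of $\alpha_{n-2}$ contains a ticket with station $\mu$ and target $\delta_t$. By Lemmas 4(b) and 5, these tickets deliver infinitely many good side-$i$ balls into $[\alpha_n]$.

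Consider one of these balls at the moment of delivery. Its $\alpha_{n-2}$-state is $\mu$. By Lemma 4, it has never before been in $[\alpha_{n-2}]$. A ball can enter a set $B_\alpha$ only while it is in $[\alpha]$. So, if $n\ge1$, this ball is not in $B_{\alpha_{n-1}}$. Its $\alpha_n$-state is therefore $\mu$ or $\mu\cup\{n\}$, and both are $i$-moves from $\mu$.

If $v_r^i(\mu)<0$, then by (V1) all these balls have negative $v_r^i$ at delivery. This contradicts Lemma 8(c). Hence $v_r^i(\mu)\ge0$, and Lemma 3 applies.

Now consider a side-$j$ ball at the moment it enters $[\alpha_n]$. It is not yet in $B_{\alpha_n}$. So its $\alpha_n$-state $\nu$ is contained in $C_{n-1}$ and equals its $\alpha_{n-1}$-state. By induction, $v_q^j(\nu)\le0$. By Lemma 3, $v_r^j(\nu)\le0$. By Lemma 8(a), this inequality persists as long as the ball is in $[\alpha_n]$. ∎

Combining Lemmas 8(b) and 10, for each $n$ we obtain:
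$$\text{almost all good balls, on both sides, have a final $\alpha_n$-state $\nu$ with $p_{\alpha_n}(\nu)=0$.}\tag{4}$$

**Lemma 11.** *For every $n$ and every $\nu\subseteq C_n$, infinitely many good balls on side 0 have final $\alpha_n$-state $\nu$ if and only if infinitely many good balls on side 1 do.*

*Proof.* Suppose only finitely many good side-$i$ balls have final $\alpha_n$-state $\nu$. Choose $m\ge\max(n,0)$ of parity $i$, larger than all these balls. Let $\gamma$ be the parent of $\alpha_m$. It is a true test of rank $m$ and side $i$, and $p_\gamma=p_{\alpha_m}$.

Let $\xi\subseteq C_m$ satisfy $\xi\cap C_n=\nu$, and suppose that $p_\gamma(\xi)=0$. Then $\gamma^\frown(\xi,m)$ is a child of $\gamma$ whose assertion holds. It lies to the left of all gate children of $\gamma$, including $\alpha_m$, so it is visited finitely often. By Lemma 7(b), it is ready at all sufficiently late visits to $\gamma$. But then $\alpha_m$ is visited only finitely often, a contradiction.

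Thus $p_{\alpha_m}(\xi)\ne0$ whenever $\xi\cap C_n=\nu$. By (4) for $m$, only finitely many good balls on either side have final $\alpha_n$-state $\nu$. ∎

## 6. Proof of Theorem B

For $c\ge0$, put $Z^d_c=Z^d_{\alpha_c,c}$. Explicitly,
$$Z^0_{2e}=W_e,\qquad Z^1_{2e}=B_{\alpha_{2e}},\qquad Z^0_{2e+1}=B_{\alpha_{2e+1}},\qquad Z^1_{2e+1}=W_e.$$
These sets are c.e., and $\emptyset''$ computes their indices. The *$n$-state* of $x\in X_d$ is $\{c\in C_n:x\in Z^d_c\}$, which is its final $\alpha_n$-state.

We define $\pi$ by the usual back-and-forth argument (cf. [13]). At step $t$, let $d=t\bmod2$, and take the least unmatched $x\in X_d$. Find the largest $n$ with $-1\le n\le t$ such that some unmatched $y\in X_{1-d}$ has the same $n$-state as $x$. Such an $n$ exists because $X_{1-d}$ is infinite. Match $x$ with the least such $y$.

This defines a bijection $\pi:X_0\to X_1$. Given the indices of the sets $Z^d_c$, the questions asked at each step are $\Sigma^0_2$. Hence $\pi\le_T\emptyset''$.

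Fix $n$. At almost every step, $t\ge n$ and the $n$-state of the chosen $x$ is shared by infinitely many members of $X_d$. By Lemma 11, it is then shared by infinitely many members of $X_{1-d}$. So almost all matched pairs have the same $n$-state. Consequently, for every $e$,
$$\pi[W_e\cap X_0]=^*B_{\alpha_{2e}}\cap X_1,\qquad \pi^{-1}[W_e\cap X_1]=^*B_{\alpha_{2e+1}}\cap X_0.$$

Each $\mathcal E(X_d)$ is closed under finite changes within $X_d$. Therefore $S\mapsto\pi[S]$ maps $\mathcal E(X_0)$ onto $\mathcal E(X_1)$. It preserves inclusion and finiteness in both directions, so it is a lattice isomorphism and induces one modulo finite sets. The displayed equations give the required $\emptyset''$-computable index maps. This proves Theorem B, and hence Theorem A. ∎
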